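\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,bm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[2]{\smallskip\noindent\underline{Step #1}. (#2)}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[Regularity of free surfaces in nonlinear elasticity]{Regularity of free surfaces in nonlinear elasticity without curvature regularization}
\author{Claude}
\date{Autonomous unpublished manuscript}

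\begin{abstract}
We prove a regularity theorem for energy minimizing voids in a hyperelastic solid in every dimension $d\ge2$. The energy consists of a quasiconvex bulk term with $p$-growth and of the area of the free surface, with collapsed voids counted twice. It contains no curvature term, and the strain need not be small. We show that the free surface is $C^2$-rectifiable and that the deformation has a tangential gradient almost everywhere on it. Near almost every point where this gradient satisfies the Ball--Marsden condition of quasiconvexity at the boundary in its strong form, the surface and the deformation are of class $C^{1,\alpha}$. The weak form of the same condition is necessary. As an application, we treat finite elasticity with typical strain $\delta$. There the condition holds automatically almost everywhere on the set where the mean curvature is below $c\delta^{-2}$. In particular, collapsed voids are regular almost everywhere for small $\delta$, and as $\delta\to0$ no singular area accumulates on the reduced boundary of the limiting void.
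\end{abstract}

\maketitle

\section{Introduction}

A stressed elastic solid can release energy by changing its shape, and surface tension resists this change. The variational theory of stress driven rearrangement instabilities (SDRI) describes this competition. One of its basic questions is whether an optimal surface is smooth. We study this question for nonlinearly elastic solids in any dimension.

\textbf{Background and motivation:} {\sc Friedrich, Kreutz, and Zemas} \cite{FKZ} extended the rigidity estimate of {\sc Friesecke, James, and M\"uller} \cite{FJM} to variable domains in dimensions $d=2,3$, and used it to linearize models for voids and thin films. Their free surfaces are $C^2$ by assumption. Their energy contains an integral of a power of the second fundamental form, and this term controls the rigidity constant. The underlying model for voids has no such term. For isotropic surface tension its relaxation, due to {\sc Braides, Chambolle, and Solci} \cite{BCS}, is
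\begin{equation}\label{eq:intro}
\EE_\delta(y,A)=\frac1{\delta^2}\int_A W(\nabla y)\,{\rm d}x+\HH^{d-1}(\partial^*A\cap\Omega)+2\,\HH^{d-1}(J_y\cap A^1).
\end{equation}
Here $A\subset\Omega$ is occupied by the material, $\Omega\setminus A$ is the void, $y$ is the deformation, and $\delta>0$ is the typical strain. The last term accounts for voids that have collapsed into cracks. A minimizer is a priori only a set of finite perimeter paired with a $GSBV$ function. We ask how much of the smoothness imposed in \cite{FKZ} follows from minimality alone.

For linear elasticity in the plane, regularity was proved for films in \cite{FFLMo} and for star-shaped voids in \cite{FFLMi}. Both proofs start from a ball condition that goes back to \cite{CL}. For linear elasticity in higher dimensions, relaxation and existence were established in \cite{CF}, and existence together with essential closedness of the free surface in \cite{KP}. Interfaces between two nondegenerate materials have been studied since \cite{AB,Lin}. For vectorial nonlinear energies, the regularity of such an interface is obtained in \cite{CFP1} under a closeness condition on the two materials, and the results of \cite{CFP2} for quasiconvex energies concern the deformation outside a Lebesgue null set. For \eqref{eq:intro} with a frame-indifferent polyconvex density in dimension three, we know of no earlier theorem that provides a smooth point of the free surface.

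The usual proofs require solutions of the elastic problem to have energy of order $r^{d-1+\alpha}$ in balls of radius $r$, so that the bulk term is a perturbation of the area. No such estimate is available in nonlinear elasticity. Even smooth uniformly convex integrals have singular minimizers \cite{SY}. For quasiconvex integrals, the theorem of {\sc Evans} \cite{Ev} gives smoothness only outside a Lebesgue null set, and that set could contain the entire free surface. We refer to \cite{KM} for the corresponding difficulty at a fixed boundary.

\textbf{The regularity result:} {\sc Ball and Marsden} \cite{BM} showed that the gradient $F$ of a $C^1$ minimizer, at a point of a traction-free boundary with normal $\nu$, satisfies
\begin{equation}\label{eq:BM}
\int_{\{z\cdot\nu<0\}}\big(W(F+\nabla w)-W(F)\big)\ge c\int_{\{z\cdot\nu<0\}}|\nabla w|^2\qquad\text{for all }w\in{\rm Lip}_c(\R^d;\R^d)
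\end{equation}
with $c=0$. In mechanical terms, the surface cannot lower the energy by wrinkling or creasing. We call the state \emph{stable} in this case, and \emph{strongly stable} if \eqref{eq:BM} holds with some $c>0$.

Our main result, Theorem \ref{thm:main}, applies to every smooth quasiconvex $W$ with $p$-growth, $p\ge 2$, and to every $\delta$. It shows that the free surface of a minimizer has a mean curvature $\bm H$ and that $y$ has a tangential gradient, both $\HH^{d-1}$-almost everywhere. It therefore makes sense to ask whether a point of the surface is stable. The theorem then asserts that, up to $\HH^{d-1}$-null sets,
\begin{equation}\label{eq:sandwich}
\{\text{strongly stable points}\}\subset\{\text{regular points}\}\subset\{\text{stable points}\}.
\end{equation}
Near a regular point the surface consists of one or two $C^{1,\alpha}$ sheets, and $y$ is $C^{1,\alpha}$ up to each of them. Thus the Ball--Marsden condition characterizes regularity, except at states that lie exactly on the threshold of instability.

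\textbf{Proof strategy and discussion:} In \eqref{eq:intro} one may discard any part of the material, and this never increases the elastic energy. So $A$ minimizes the area from one side, whatever $W$ is. One-sided minimality and the resulting viscosity bound on the curvature are familiar in shape optimization, see \cite{DLPV}. We use them in three ways.

First, they give a Sobolev inequality on the unknown cracked domain, and they allow us to treat the two sides of a collapsed void as separate minimizers. Second, almost every point of the surface can be touched from the void by a paraboloid. This follows from the Alexandrov--Bakelman--Pucci method, in the form used by {\sc Savin} \cite{Sav} and, for second order rectifiability, by {\sc Santilli} \cite{San}. Third, removing a thin layer below the contact set gives
\begin{equation}\label{eq:key}
\liminf_{\rho\to0}\rho^{-d}\int_{A\cap B_\rho(x)}W(\nabla y)\le C\delta^2\big(\Lambda+|\bm H(x)|\big)
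\end{equation}
at almost every point $x$ of the surface, where $\Lambda$ bounds the cost of a change of volume. This estimate replaces the missing decay of the elastic energy.

By \eqref{eq:key}, blow-ups exist and minimize the elastic energy in a half-ball. We show that their boundary values are affine. A comparison with two opposite inner variations, related to the identities of Rellich and of {\sc Knops and Stuart} \cite{KS}, then produces a smaller ball in which $y$ is nearly affine. There we apply an $\eps$-regularity theorem. Its proof combines the scheme of \cite{Ev} (see \cite{CC} for a version at a fixed boundary), Lipschitz truncation as in \cite{AF}, and the form of De Giorgi's lemma due to {\sc Tamanini} \cite{Ta}. The singular set therefore cannot have density one at a typical strongly stable point, which proves \eqref{eq:sandwich}.

\textbf{Applications to finite elasticity:} Suppose that $W$ vanishes on $SO(d)$ and controls $\dist^2(\cdot,SO(d))$. Then \eqref{eq:key} and the estimate of \cite{FJM} imply strong stability almost everywhere on the set where $\delta^2(\Lambda+|\bm H|)$ is small. This gives statements without any stability hypothesis. If $\delta^2\Lambda$ is small, almost every point of a collapsed void is regular. So is almost every point that can be touched from the void by a ball of radius $C\delta^2$ (Theorem \ref{thm:elastic}). As $\delta\to0$, the area of the singular sets does not accumulate on the reduced boundary of the limiting void (Theorem \ref{thm:limit}).

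We do not prove that the points which fail to be strongly stable form a null set. Anisotropic surface energies, the graph constraint of thin films, and densities that blow up as $\det F\to0$ are not treated.

\textbf{Organization of the paper and notation:} The main theorem is stated in Subsection \ref{sec:statement} and deduced from four propositions in Subsection \ref{sec:proof}. These are proved in Subsections \ref{sec:removal}--\ref{sec:blowup}. Section \ref{sec:appl} contains the applications, and Appendix \ref{sec:app} states the results quoted from the literature.

We write $\HH=\HH^{d-1}$, $d'=d/(d-1)$, and $z=(z',z_d)$. Lebesgue measure is denoted by $|\cdot|$, and $B'_r$ is the ball of radius $r$ about the origin in $\R^{d-1}$. For a set $S$ of finite perimeter, $S^1$ is the set of its points of density one, $\partial^*S$ its reduced boundary, $\nu_S$ its outer normal, and $P(S;U)$ its perimeter in $U$. Half-spaces $\Pi$ are open and need not have the origin on their boundary. We set $V(\xi)=|\xi|^2+|\xi|^p$. The constants $c,C>0$ may change from line to line.

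\section{A regularity result for free surfaces}\label{sec:main}

\subsection{Statement of the regularity result}\label{sec:statement}

Let $d\ge2$ and $p\ge2$, and let $\Omega\subset\R^d$ be open and bounded. Throughout the paper,
\begin{equation}\label{eq:W}
W\in C^\infty(\R^{d\times d};[0,\infty))\ \text{ is quasiconvex},\qquad c|F|^p-C\le W(F)\le C(1+|F|^p).
\end{equation}
As is well known, this implies $|DW(F)|\le C(1+|F|^{p-1})$.

A \emph{configuration} is a pair $(y,A)$, where $A\subset\Omega$ has finite perimeter and $y\in GSBV^p(\Omega;\R^d)$ vanishes outside $A$. Boundaries are taken relative to $\Omega$. We define the collapsed voids, the free surface, and the surface measure by
\[
K=J_y\cap A^1,\qquad \Gamma=\partial^*A\cup K,\qquad \sigma=\HH\llcorner\partial^*A+2\,\HH\llcorner K.
\]
The energy in an open set $U$ is $\EE_\delta(y,A;U)=\delta^{-2}\int_{A\cap U}W(\nabla y)+\sigma(U)$.

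\begin{definition}[Minimizers]
Let $\Lambda\ge0$ and $r_0>0$. A configuration $(y,A)$ is a \emph{$(\Lambda,r_0)$-minimizer} of $\EE_\delta$ if
\[
\EE_\delta(y,A;B)\le\EE_\delta(\tilde y,D;B)+\Lambda|A\triangle D|
\]
for every ball $B\Subset\Omega$ of radius at most $r_0$ and every configuration $(\tilde y,D)$ that agrees with $(y,A)$ outside a compact subset of $B$.
\end{definition}

This includes minimizers with any boundary conditions and with a prescribed or penalized volume of the void, see Proposition \ref{prop:exact}.

\begin{definition}[Regular points]
A point $x\in\Gamma$ is \emph{regular} if the following holds in a ball $B$ about $x$, for some $\alpha>0$. Up to a null set, $A\cap B$ is the union of one or two disjoint open sets. Each of them is the part of $B$ on one side of a $C^{1,\alpha}$ hypersurface through $x$, and on each of them $y$ is $C^{1,\alpha}$ up to the boundary. All other points of $\Gamma$ are \emph{singular}.
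\end{definition}

The map $y$ has one trace from within $A$ at $\HH$-a.e.\ point of $\partial^*A$, and two traces at $\HH$-a.e.\ point of $K$. If a trace is approximately differentiable along $\Gamma$ at a point with normal $\nu$, its \emph{tangential gradient} is a linear map $\nu^\perp\to\R^d$.

\begin{definition}[Stability]
A pair $(F,\nu)\in\R^{d\times d}\times\mathbb S^{d-1}$ is \emph{stable} if $DW(F)\nu=0$ and \eqref{eq:BM} holds with $c=0$. It is \emph{strongly stable} if $DW(F)\nu=0$ and \eqref{eq:BM} holds with some $c>0$. A point of $\Gamma$ with normal $\nu$ is (strongly) stable if each trace of $y$ there has a tangential gradient of the form $F|_{\nu^\perp}$ with $(F,\nu)$ (strongly) stable.
\end{definition}

The sign of $\nu$ is irrelevant, as one sees by replacing $w(z)$ with $-w(-z)$.

\begin{theorem}[Regularity of free surfaces]\label{thm:main}
Let $W$ satisfy \eqref{eq:W}, let $\delta>0$, and let $(y,A)$ be a $(\Lambda,r_0)$-minimizer of $\EE_\delta$.
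\begin{itemize}
\item[(i)] Up to an $\HH$-null set, $\Gamma$ is covered by countably many $C^2$ hypersurfaces, and the traces of $y$ are approximately differentiable $\HH$-a.e.\ on $\Gamma$. The mean curvature satisfies $\bm H\le\Lambda$ a.e.\ on $\partial^*A$ and $|\bm H|\le\Lambda$ a.e.\ on $K$.
\item[(ii)] $\HH$-almost every strongly stable point of $\Gamma$ is regular.
\item[(iii)] Every regular point of $\Gamma$ is stable.
\end{itemize}
\end{theorem}

Here $\bm H$ is the sum of the principal curvatures of the covering hypersurfaces, which is well defined $\HH$-a.e. On $\partial^*A$ the sign is chosen so that $\bm H\ge0$ for convex $A$. The regular points form a relatively open subset of $\Gamma$.

\begin{corollary}[Version for convex densities]\label{cor:convex}
If in addition $D^2W\ge c\,{\rm Id}$ with $c>0$, then $\HH$-almost every point of $\Gamma$ is regular.
\end{corollary}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:proof}

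Dividing both the space variable and $y$ by $\delta^2$ turns a $(\Lambda,r_0)$-minimizer of $\EE_\delta$ into a $(\delta^2\Lambda,\delta^{-2}r_0)$-minimizer of $\EE_1$. Gradients are unchanged, and $\bm H$ is multiplied by $\delta^2$. In the rest of Section \ref{sec:main} we therefore take $\delta=1$, write $\EE=\EE_1$, and let $(y,A)$ be a $(\Lambda,r_0)$-minimizer. A ball $B_r(x)$ is \emph{admissible} if $B_r(x)\Subset\Omega$, $r\le r_0$, and $\Lambda r\le1$. We set
\begin{align*}
e(x,r,\nu)&=r^{1-d}\Big(\int_{\partial^*A\cap B_r(x)}(1-\nu_A\cdot\nu)\,{\rm d}\HH+2\,\HH(K\cap B_r(x))\Big),\\
\Theta(x)&=\liminf_{r\to0}r^{-d}\int_{A\cap B_r(x)}W(\nabla y).
\end{align*}
The first proposition reduces collapsed voids to boundaries.

\begin{proposition}[Splitting of collapsed voids]\label{prop:split}
Up to an $\HH$-null set, $K$ is covered by countably many sets $\partial^*A^+\cap\partial^*A^-\cap B$ with the following properties. The set $B$ is a ball, $A^+$ and $A^-$ form a partition of $A\cap B$, and both $(\chi_{A^\pm}y,A^\pm)$ are $(\Lambda,r_0)$-minimizers in $B$.
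\end{proposition}

\begin{proposition}[Curvature and strain on the free surface]\label{prop:curv}
Up to an $\HH$-null set, $\partial^*A$ is covered by countably many $C^2$ hypersurfaces. At $\HH$-a.e.\ $x\in\partial^*A$ the trace of $y$ is approximately differentiable, $\bm H(x)\le\Lambda$, and
\begin{equation}\label{eq:Theta}
\Theta(x)\le C(d)\big(\Lambda+|\bm H(x)|\big).
\end{equation}
\end{proposition}

We call $x\in\partial^*A$ \emph{typical} if $\Theta(x)<\infty$, the trace of $y$ is approximately differentiable at $x$, and $e(x,r,\nu_A(x))\to0$ as $r\to0$. The last condition holds at every point of $\partial^*A$ where $K$ has density zero. So $\HH$-a.e.\ point of $\partial^*A$ is typical.

\begin{proposition}[$\eps$-regularity]\label{prop:eps}
Let $(F_0,\nu_0)$ be strongly stable. There is $\eps>0$, depending on $d,W,F_0,\nu_0$, and $\Lambda$, with the following property. If $B_r(x_0)$ is admissible and
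\begin{equation}\label{eq:small}
r+e(x_0,r,\nu_0)+r^{-d}\int_{A\cap B_r(x_0)}V(\nabla y-F_0)\le\eps,
\end{equation}
then every point of $\partial^*A\cap B_{r/2}(x_0)$ is regular.
\end{proposition}

\begin{proposition}[Balls with small excess]\label{prop:balls}
Let $x\in\partial^*A$ be typical, with normal $\nu_0$ and tangential gradient $F_0|_{\nu_0^\perp}$, where $(F_0,\nu_0)$ is strongly stable. For every $\eps>0$ there are radii $\rho_k\to0$ and balls $B_{r_k}(x_k)\subset B_{\rho_k}(x)$ that satisfy \eqref{eq:small} and
\[
\liminf_{k\to\infty}\rho_k^{1-d}\,\HH\big(\partial^*A\cap B_{r_k/2}(x_k)\big)>0.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
On $\partial^*A$, assertion (i) is contained in Proposition \ref{prop:curv}. By Propositions \ref{prop:eps} and \ref{prop:balls}, the regular part of $\partial^*A$ has positive upper density at every typical strongly stable point. By the differentiation theorem for $\HH\llcorner\partial^*A$, it has density zero at $\HH$-a.e.\ singular point of $\partial^*A$. This proves (ii) on $\partial^*A$.

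On $K$ we apply these conclusions to the two minimizers of Proposition \ref{prop:split}. At $\HH$-a.e.\ point of $\partial^*A^+\cap\partial^*A^-$ the mean curvatures of $A^+$ and $A^-$ are opposite. Both are at most $\Lambda$, so $|\bm H|\le\Lambda$. A point that is regular for both minimizers is regular for $(y,A)$.

For (iii), let $x$ be regular and let $A'$ be one of the open sets in the definition. If there are two such sets, then $x\in J_y$, so near $x$ their common boundary belongs to $K$. In either case, for $w\in{\rm Lip}_c(\R^d;\R^d)$ and small $\rho$ we may add $\rho\,w((\cdot-x)/\rho)$ to $y$ on $A'$ without increasing $\sigma$. Dividing the resulting inequality by $\rho^d$ and letting $\rho\to0$ gives \eqref{eq:BM} with $c=0$, where $F$ is the limit of $\nabla y$ at $x$ from within $A'$. Its first variation is $DW(F)\nu=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:convex}]
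Given a tangential gradient on $\nu^\perp$, let $F$ minimize $W$ among its linear extensions to $\R^d$. Then $DW(F)\nu=0$, so $DW(F):\nabla w$ has zero integral over the half-space. Uniform convexity now gives \eqref{eq:BM} with $c>0$, and Theorem \ref{thm:main}(i),(ii) apply.
\end{proof}

\subsection{Removal of material: Proof of Proposition \ref{prop:split}}\label{sec:removal}

Let $S\subset A$ have finite perimeter and be compactly contained in an admissible ball. We compare $(y,A)$ with $(\chi_{A\setminus S}y,A\setminus S)$. The competitor loses $\partial^*A\cap\partial^*S$ and the part of $K$ in $S^1\cup\partial^*S$, and it gains the boundary $\partial^*S\cap A^1$. Hence
\[
\int_SW(\nabla y)+\HH(\partial^*S\cap\partial^*A)+2\HH\big(K\cap(S^1\cup\partial^*S)\big)\le\HH(\partial^*S\cap A^1)+\Lambda|S|.
\]
For $S=A\cap U$, where $U$ is a Lipschitz open set with $\HH(\Gamma\cap\partial U)=0$, this reads
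\begin{equation}\label{eq:R2}
\int_{A\cap U}W(\nabla y)+\sigma(U)\le\HH(A^1\cap\partial U)+\Lambda|A\cap U|.
\end{equation}
For general $S$, adding $\HH(\partial^*S\cap A^1)$ to both sides gives
\begin{equation}\label{eq:R1}
\int_SW(\nabla y)+P(S)\le2\,\HH(\partial^*S\setminus\Gamma)+\Lambda|S|.
\end{equation}
In a ball of radius $r$ we have $|S|\le rP(S)/d$. So the last term can be absorbed, and
\begin{equation}\label{eq:iso}
|S|^{1/d'}\le C\,\HH(\partial^*S\setminus\Gamma).
\end{equation}
The free surface does not appear on the right-hand side of this isoperimetric inequality.

With $S=A\cap B_r(x)$ and $m(r)=|S|$, \eqref{eq:iso} gives $m^{1/d'}\le Cm'$ a.e. Thus $m(r)\ge cr^d$ if $x$ is in the support of $\chi_A$. By Lebesgue's theorem this support differs from $A$ by a null set. From now on we replace $A$ by it. Then $A$ is relatively closed, $\Gamma\subset A$, and
\begin{equation}\label{eq:dens}
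|A\cap B_r(x)|\ge c(d)\,r^d\qquad\text{for all admissible balls with }x\in A.
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:split}]
At $\HH$-a.e.\ $x\in K$ the two traces $y^\pm(x)$ are finite and distinct, $\partial^*A$ has density zero, and $\int_{B_r(x)}|\nabla y|=o(r^{d-1})$. Fix such a point.

\step{1}{A gap in the values of $y$} Let $w=\ell(y)$, where $\ell$ is a real affine function with $\ell(y^\pm(x))=\pm2$. For small $r$ and $t\in[\frac12,1]$ put
\[
S_t=A\cap\{|w|<t\}\cap B_{tr}(x),\qquad m(t)=\int_{S_t}\big(|\nabla w|+r^{-1}\big).
\]
The coarea formula for $\max\{|w|,|\cdot-x|/r\}$ gives $\HH(\partial^*S_t\setminus\Gamma)\le m'(t)$ for a.e.\ $t$. By \eqref{eq:R1}, \eqref{eq:W}, and the isoperimetric inequality, for small $r$ we have
\[
\int_{S_t}|\nabla y|^p+|S_t|^{1/d'}\le Cm'(t).
\]
Let $a=(1-1/p)/(d-1)$ and $n=r^{1-d}m$. H\"older's inequality yields $n\le C(n')^{1+a}+C(n')^{d'}$, with $C$ independent of $r\le1$. Hence $n'\ge c\min\{1,n^{1/(1+a)}\}$ a.e. As $n$ is nondecreasing, $n(\frac12)>0$ would imply $n(1)\ge c$. But $n(1)\to0$ as $r\to0$ by the choice of $x$. So for small $r$ we have $|w|\ge\frac12$ a.e.\ on $A\cap B$, where $B=B_{r/2}(x)$.

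Set $A^\pm=A\cap B\cap\{\pm w>0\}$ and $y_\pm=\chi_{A^\pm}y$. By the coarea formula, $A^\pm$ have finite perimeter, and their reduced boundaries in $B$ lie in $\Gamma$ up to null sets. Almost every point of $\partial^*A\cap B$ belongs to exactly one of them, and almost every point of $K\cap B$ to both or to neither. Therefore $\sigma$ is the sum of the surface measures of $(y_\pm,A^\pm)$ in $B$.

\step{2}{Minimality of each side} Let $(\tilde y,D)$ be a competitor for $(y_+,A^+)$. All energies and perimeters below are taken in the ball of comparison, and maps are restricted to the indicated set. When two configurations with disjoint materials are joined, the energy of the union is at most the sum of their energies. Changing one side at a time, we thus obtain from Step 1
\begin{align}
\EE(y_+,A^+)&\le\EE(\tilde y,D\setminus A^-)+\Lambda|A^+\triangle(D\setminus A^-)|,\label{eq:side1}\\
\EE(y_-,A^-)&\le\EE(y_-,A^-\setminus D)+\Lambda|A^-\cap D|.\label{eq:side2}
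\end{align}
The difference between energy and perimeter does not increase when a configuration is restricted to a subset. So \eqref{eq:side2} gives $P(A^-)\le P(A^-\setminus D)+\Lambda|A^-\cap D|$. Together with the submodularity inequality $P(D\setminus A^-)+P(A^-\setminus D)\le P(D)+P(A^-)$, this implies
\[
\EE(\tilde y,D\setminus A^-)\le\EE(\tilde y,D)+P(D\setminus A^-)-P(D)\le\EE(\tilde y,D)+\Lambda|A^-\cap D|.
\]
Inserting this in \eqref{eq:side1}, we get $\EE(y_+,A^+)\le\EE(\tilde y,D)+\Lambda|A^+\triangle D|$. The same argument applies to $A^-$.

\step{3}{Covering} The blow-up of $A^+$ at $x$ is a half-space, and $\partial^*A$ has density zero at $x$. So $K\cap\partial^*A^+\cap\partial^*A^-\cap B$ has positive lower density at $x$. A countable union of such sets with maximal measure therefore has positive lower density at $\HH$-a.e.\ point of $K$. By the differentiation theorem it covers $K$ up to a null set.
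\end{proof}

\subsection{Touching from the void: Proof of Proposition \ref{prop:curv}}\label{sec:touch}

For $q\in C^{1,1}_{\rm loc}(\R^{d-1})$ let $X=(-\nabla q,1)/\sqrt{1+|\nabla q|^2}$ and $\bm H_q=\Div X$. Let $N$ be an open subset of an admissible ball, let $U=N\cap\{z_d>q(z')\}$, and suppose that $A\cap U\Subset N$. If $\HH(\Gamma\cap{\rm graph}\,q)=0$, the divergence theorem gives
\[
\HH(A^1\cap\partial U)=\int_{\partial^*A\cap U}X\cdot\nu_A\,{\rm d}\HH-\int_{A\cap U}\bm H_q.
\]
So \eqref{eq:R2} becomes
\begin{equation}\label{eq:cap}
\int_{A\cap U}W(\nabla y)+\int_{\partial^*A\cap U}(1-X\cdot\nu_A)\,{\rm d}\HH+2\HH(K\cap U)\le\int_{A\cap U}(\Lambda-\bm H_q).
\end{equation}
The condition on the graph is removed by applying this to $q+h$ along a suitable sequence $h\downarrow0$.

It follows that
\begin{equation}\label{eq:visc}
\bm H_q(x')\le\Lambda\qquad\text{if }x\in A,\ x_d=q(x'),\text{ and }A\subset\{z_d\le q(z')\}\text{ near }x,
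\end{equation}
for every smooth $q$. Otherwise the right-hand side of \eqref{eq:cap}, applied to $q+|z'-x'|^4-t$ with small $t>0$, would be negative by \eqref{eq:dens}. By comparison with quadratic polynomials, \eqref{eq:visc} also holds if $q$ only has a second order Taylor expansion at $x'$.

A \emph{good piece} is a compact subset $T$ of $\partial^*A$, contained in an admissible ball, that has the following form in suitable orthonormal coordinates. It is the graph of some $g\in C^2(\R^{d-1})$ over a compact set $T'$ on which $|\nabla g|\le\frac12$, and
\begin{equation}\label{eq:good}
A\subset\{z_d\le g(z')+C\dist^2(z',T')\}\qquad\text{in a neighborhood of }T
\end{equation}
for some $C$. Compact subsets of good pieces are good pieces.

\begin{lemma}[Measure of the contact set]\label{lem:ABP}
For every $\theta\in(0,1)$ there is $\eps=\eps(d,\theta)>0$ with the following property. Suppose that $B_{2r}(x)$ is admissible, $\Lambda r\le\eps$, and $|(A\triangle\Pi)\cap B_{2r}(x)|\le\eps r^d$ for a half-space with $x\in\partial\Pi$. Then $B_r(x)$ contains countably many good pieces whose union has measure at least $(1-\theta)|B'_r|$ and on which $-C(d)/r\le\bm H\le\Lambda$.
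\end{lemma}

\begin{proof}
We only use \eqref{eq:dens} and \eqref{eq:visc}, so we may rescale to $x=0$, $r=1$, $\Pi=\{z_d<0\}$, and $\Lambda\le\eps$. We write $o(1)$ for quantities that tend to zero with $\eps$. Let $A_0=A\cap\overline B_{3/2}$. By \eqref{eq:dens}, $z_d\le o(1)$ on $A_0$. Moreover, each point of $\partial\Pi\cap B_1$ is within distance $o(1)$ of $A_0$. For $\xi\in\Xi:=\overline{B'_{1-\theta/d}}$ let
\[
m(\xi)=\max_{w\in A_0}\big(w_d-\tfrac12|w'-\xi|^2\big).
\]
Every maximizer is within distance $o(1)$ of $(\xi,0)$. Let $Z$ be the compact set of the projections $w'$ of all maximizers, for all $\xi\in\Xi$.

\step{1}{Measure of $Z$} For $t\in(0,1)$ consider the semiconvex function
\[
g_t(z')=\max_{w\in A_0}\big(w_d-\tfrac1{2t}|w'-z'|^2\big).
\]
Let $Z_t$ be the set of points $z'$ that maximize $g_t-\frac12|\cdot-\xi|^2$ for some $\xi\in\Xi$. For such $z'$ and $\xi$, any $w$ attaining the maximum in $g_t(z')$ maximizes $w_d-|w'-\xi|^2/(2+2t)$ over $A_0$, and $z'=(w'+t\xi)/(1+t)$. In particular $|w-(\xi,0)|=o(1)$.

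At the points of $Z_t$, the semiconvex function $g_t$ is touched from above by paraboloids of fixed opening. Hence it is differentiable there, $\nabla g_t$ is Lipschitz on $Z_t$, and $\nabla g_t(z')=z'-\xi=o(1)$. At a.e.\ $z'\in Z_t$, Alexandrov's theorem gives a second order expansion with $D^2g_t\le{\rm Id}$. A translate of the graph of $g_t$ touches $A$ from above at $w$, so $\bm H_{g_t}(z')\le\eps$ by \eqref{eq:visc}. Thus ${\rm Id}-D^2g_t$ is nonnegative and has trace at most $d-1+o(1)$. Its determinant is therefore at most $1+o(1)$.

The area formula for $z'\mapsto z'-\nabla g_t(z')$ now gives $|\Xi|\le(1+o(1))|Z_t|$. As $t\to0$, all accumulation points of the sets $Z_t$ lie in $Z$. Hence $|Z|\ge(1-\theta)|B'_1|$ if $\eps$ is small.

\step{2}{Good pieces} The function $\bar g=\min_{\xi\in\Xi}\big(m(\xi)+\frac12|\cdot-\xi|^2\big)$ is semiconcave, and $A_0$ lies below its graph. The graph over $Z$ consists of the maximizers. At these points both $A$ and its complement have positive lower density. By Federer's theorem, $\HH$-almost all of them belong to $\partial^*A$.

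By the theorems of Alexandrov, Lusin, and Whitney (see \cite{EG}), $Z$ is up to a null set a countable union of compact sets $T'$ with the following properties. The graph of $\bar g$ over $T'$ lies in $\partial^*A$, and at each point of $T'$ the function $\bar g$ has the same second order expansion as some $g\in C^2(\R^{d-1})$. For $x'\in T'$ and $z\in A_0$ we have
\[
z_d\le\bar g(z')\le g(x')+\nabla g(x')\cdot(z'-x')+\tfrac12|z'-x'|^2\le g(z')+C|z'-x'|^2.
\]
This gives \eqref{eq:good}. On $T'$ we also have $\nabla g=o(1)$ and $D^2g\le{\rm Id}$, which bounds $\bm H$ from below. The upper bound is \eqref{eq:visc}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:curv}]
By Lemma \ref{lem:ABP}, a countable union of good pieces with maximal measure has positive lower density at every point of $\partial^*A$. So it covers $\partial^*A$ up to a null set. The same is true if we only use pieces on which $\bm H\le\Lambda$. It remains to prove the assertions about $y$ on a fixed good piece $T$.

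\step{1}{Proof of \eqref{eq:Theta}} Let $\Delta$ be the regularized distance to $T'$, see \cite[Chapter VI, Theorem 2]{St}. The function $\Delta^2$ is of class $C^{1,1}$ and comparable to $\dist^2(\cdot,T')$. Its first and second derivatives vanish a.e.\ on $T'$. For large $C_1$, the function $q=g+C_1\Delta^2$ satisfies $A\cap N\subset\{z_d\le q(z')-\dist^2(z',T')\}$ in a neighborhood $N$ of $T$. With $U_t=N\cap\{z_d>q-t\}$ we have
\[
A\cap U_t\subset\{\dist^2(z',T')<t,\ q-t<z_d\le q\}.
\]
These sets shrink to $T$ as $t\to0$. So \eqref{eq:cap} applies for small $t$ and gives
\[
\limsup_{t\to0}\frac1t\int_{A\cap U_t}W(\nabla y)\le\int_{T'}(\Lambda+|\bm H_g|).
\]
For $x\in T$ and small $t$ we have $B_{t/2}(x)\subset U_t$. Also, $\HH(T\cap B_{t/2}(z))\le C(d)t^{d-1}$ for every $z$. By Fatou's lemma and Fubini's theorem,
\[
\int_T\Theta\,{\rm d}\HH\le C(d)\int_T(\Lambda+|\bm H|)\,{\rm d}\HH.
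\]
This holds for every compact subset of $T$ as well, which proves \eqref{eq:Theta}.

\step{2}{Oscillation of the trace} Let $Y$ be the trace of $y$ on $\partial^*A$. We claim that for every $\theta\in(0,1)$ and every density point $x\in T$ of $T$ in $\partial^*A$, there are $M$ and vectors $b_r$ such that
\begin{equation}\label{eq:osc}
\HH\big(\{z\in\partial^*A\cap B_r(x)\colon|Y(z)-b_r|>Mr\}\big)\le\theta|B'_r|\qquad\text{for all small }r.
\end{equation}
In this step constants may depend on $x$. Choose coordinates with $x=0$ and $\nu_A(x)=e_d$. For some $a>0$ we have $A\subset\{z_d\le a|z'|^2\}$ and $T\subset\{|z_d|\le a|z'|^2\}$ near $0$. Let
\[
Q=B'_r\times(-3ar^2,2ar^2),\qquad Q^-=B'_r\times(-3ar^2,-ar^2).
\]
We apply \eqref{eq:cap} with $q=5a|z'|^2-9ar^2$. Then $Q\subset U$, $|A\cap U|\le Cr^{d+1}$, and $|X-e_d|\le Cr$ on $Q$. Since $\HH(\partial^*A\cap Q)\le Cr^{d-1}$, we obtain
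\begin{equation}\label{eq:box}
\int_{A\cap Q}|\nabla y|+\int_{\partial^*A\cap Q}|\nu_A-e_d|^2\,{\rm d}\HH+\HH(K\cap Q)\le Cr^{d+1}.
\end{equation}

We first consider $Q^-$. It does not meet $T$, so $\HH(\partial^*A\cap Q^-)=o(r^{d-1})$. By \eqref{eq:box} and the Cauchy--Schwarz inequality, $\int_{\partial^*A\cap Q^-}|\nu_A'|\,{\rm d}\HH=o(r^d)$. The map $(z',z_d)\mapsto(z'/r,z_d/r^2)$ sends $Q^-$ to a fixed cylinder. It multiplies a surface element with normal $\nu$ by at most $r^{-d}|\nu'|+r^{1-d}|\nu_d|$. In the new variables, the function $y/r$ therefore has a jump set of measure $o(1)$, and its gradient is bounded in $L^1$. By \eqref{eq:P0} there are $M\ge2$ and $b_r$ such that $|y-b_r|\le Mr/2$ on $Q^-$, outside a set of measure at most $\theta|Q^-|/2$.

We next consider the vertical segments of $Q$. All of them meet $T$, apart from a family whose projection has measure $o(r^{d-1})$. On almost every segment, the sign of $\nu_A\cdot e_d$ alternates along the points of $\partial^*A$. So a segment that meets $\Gamma$ twice contains a point of $K$ or a point with $\nu_A\cdot e_d<0$. By \eqref{eq:box} these segments project onto a set of measure $O(r^{d+1})$. On almost every remaining segment, the part below $T$ lies in $A$, and $y$ is absolutely continuous there with limit $Y$ at the top. By \eqref{eq:box}, the oscillation of $y$ on this part is at most $r$, apart from a family of measure $O(r^d)$.

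By Fubini's theorem, the set $\{z\in T\colon|z'|<r,\ |Y(z)-b_r|\le Mr\}$ has measure at least $(1-\theta/2-o(1))|B'_r|$. Since $\HH(\partial^*A\cap B_r)=(1+o(1))|B'_r|$ and the part of this set outside $B_r$ has measure $o(r^{d-1})$, \eqref{eq:osc} follows.

\step{3}{Differentiability of the trace} Fix $\theta=2^{-d-2}$. Let $T_j$ be the set of points $x\in T$ at which $Y$ is approximately continuous and at which, for all $r<1/j$, \eqref{eq:osc} holds with $M=j$ and $\HH(\partial^*A\cap B_r(x))\ge\frac12|B'_r|$. These sets cover $T$ up to a null set.

Let $x,\tilde x\in T_j$ and $B_{r/2}(\tilde x)\subset B_r(x)$. By the choice of $\theta$, the two exceptional sets in \eqref{eq:osc} cannot cover $\partial^*A\cap B_{r/2}(\tilde x)$. Hence $|b_r(x)-b_{r/2}(\tilde x)|\le2jr$. Taking $\tilde x=x$ and summing over dyadic radii gives $|b_r(x)-Y(x)|\le4jr$. Taking $r=2|x-\tilde x|$ then gives $|Y(x)-Y(\tilde x)|\le16j|x-\tilde x|$ whenever $|x-\tilde x|<1/(2j)$. So $Y$ is locally Lipschitz on $T_j$. By Rademacher's theorem it is approximately differentiable $\HH$-a.e.\ on $T$.
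\end{proof}

\subsection{Estimates in flat balls}\label{sec:flat}

We say that an admissible ball $B_r(x)$ is \emph{$\omega$-flat} with respect to a half-space $\Pi$ if
\[
e(x,r,\nu_\Pi)+r^{-d}|(A\triangle\Pi)\cap B_r(x)|\le\omega,\qquad 0<\omega\le1.
\]
A scalar or vector function $u\in GSBV^p$ is \emph{adapted} if $J_u\cap A^1\subset K$ up to an $\HH$-null set. Subtracting an adapted function from $y$ on $A$ does not increase $\sigma$. Hence
\begin{equation}\label{eq:elmin}
\int_A\big(W(\nabla y-\nabla v)-W(\nabla y)\big)\ge0
\end{equation}
for every adapted $v$ with compact support in an admissible ball.

In this subsection, and in Lemma \ref{lem:decay}, we only use \eqref{eq:iso}, \eqref{eq:dens}, and \eqref{eq:elmin}. These are invariant under the rescaling $y\mapsto y(x+r\,\cdot)/r$, so the statements are given in $B_1$. We write $\Pi_s=\{z\in\Pi\colon\dist(z,\partial\Pi)>s\}$.

\begin{lemma}[Flat balls]\label{lem:flat}
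{\rm (i)} If $e(0,1,\nu)\le\eta$ and $\eta$ is small, then $B_1$ is $C\eta^{1/4}$-flat with respect to a half-space with normal $\nu$.

{\rm (ii)} If $B_1$ is $\omega$-flat with respect to $\Pi$ and $s=\omega^{1/2}$, then $\sigma(B_1)\le C$ and $\sigma(\Pi_s\cap B_{7/8})\le Cs$.
\end{lemma}

\begin{proof}
Slicing in the direction $\nu$ gives $\int_{\partial^*A\cap B_1}\nu_A\cdot\nu\,{\rm d}\HH\le|B'_1|$. So $\sigma(B_1)\le e(0,1,\nu)+|B'_1|$.

(i) If $h\cdot\nu\ge0$, then $(h\cdot D\chi_A)^+\le|h||\nu_A-\nu|\,\HH\llcorner\partial^*A$. We integrate this along segments, as in the proof of the Poincar\'e inequality on a convex set. It follows that the pairs $(z,\tilde z)\in(B_1\setminus A)\times(B_1\cap A)$ with $(\tilde z-z)\cdot\nu\ge0$ have measure at most $C\int_{\partial^*A\cap B_1}|\nu_A-\nu|\,{\rm d}\HH\le C\eta^{1/2}$. Choose $\Pi$ with normal $\nu$ and $|\Pi\cap B_1|=|A\cap B_1|$. The sets $B_1\cap\Pi\setminus A$ and $B_1\cap A\setminus\Pi$ have equal measure, and their product consists of such pairs. So each has measure at most $C\eta^{1/4}$.

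(ii) Choose $\varphi\in{\rm Lip}_c(\Pi\cap B_1;[0,1])$ with $\varphi=1$ on $\Pi_s\cap B_{7/8}$ and $|\nabla\varphi|\le C/s$. By the divergence theorem,
\[
\int\varphi\,{\rm d}\sigma\le\omega+\int(\chi_A-\chi_\Pi)\,\nu_\Pi\cdot\nabla\varphi\le C\omega/s.\qedhere
\]
\end{proof}

\begin{lemma}[Sobolev and Poincar\'e inequalities]\label{lem:Sob}
Let $u$ be adapted and let $q\in\{2,p\}$.

{\rm (i)} If $u$ has compact support in $B_1$, then $\|u\|_{L^{qd'}(A)}\le C\|\nabla u\|_{L^q(A)}$.

{\rm (ii)} If $B_1$ is $\omega$-flat and $\omega$ is small, there is a constant $b$, independent of $q$, such that
\[
\|u-b\|_{L^{qd'}(A\cap B_{1/2})}\le C\|\nabla u\|_{L^q(A\cap B_1)}.
\]
\end{lemma}

\begin{proof}
We may assume that $u$ is scalar. Part (i) with $q=1$ follows from \eqref{eq:iso} and the coarea formula. Applying it to the $q$-th power of a truncation of $|u|$ gives the other cases.

For (ii), let $I>\int_{A\cap B_1}|\nabla u|$ and let $c_1>0$ be a small dimensional constant. Apply \eqref{eq:P0} to $\chi_Au$ on $\Pi_s\cap B_{7/8}$, and use Lemma \ref{lem:flat}(ii). If $\omega$ is small, we find $b$ such that the sets $S_t=A\cap\{|u-b|>t\}$ satisfy $|S_t\cap B_{7/8}|\le c_1$ for $t\ge CI$. Put $m(r)=|S_t\cap B_r|$ and $h_t=\HH(\partial^*S_t\cap B_1\setminus\Gamma)$. By \eqref{eq:iso},
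\[
m^{1/d'}\le C_2(h_t+m')\qquad\text{a.e.}
\]
If $m(\frac34)^{1/d'}>2C_2h_t$, then $m'\ge m^{1/d'}/(2C_2)>0$ on $(\frac34,\frac78)$. For small $c_1$ this contradicts $m(\frac78)\le c_1$. Hence $m(\frac34)\le Ch_t$. Integration in $t$ gives $\|u-b\|_{L^1(A\cap B_{3/4})}\le CI$.

Let $f$ be a truncation of $|u-b|$, and let $\varphi$ be a cut-off function between $B_{1/2}$ and $B_{3/4}$. Define $k>1$ by $\frac1q=\frac{1-1/k}{qd'}+\frac1k$. By (i) and H\"older's inequality, with norms taken on $A\cap B_{3/4}$,
\[
\|\varphi^kf\|_{qd'}\le C\|\nabla u\|_q+C\|\varphi^{k-1}f\|_q\le C\|\nabla u\|_q+C\|\varphi^kf\|_{qd'}^{1-1/k}\|f\|_1^{1/k}.
\]
We conclude by Young's inequality and by removing the truncation.
\end{proof}

Set $W_F(\xi)=W(F+\xi)-W(F)-DW(F):\xi$. By \eqref{eq:W} we have, locally uniformly in $F$,
\begin{equation}\label{eq:WF}
\begin{gathered}
|W_F(\xi)|\le CV(\xi),\qquad|DW_F(\xi)|\le C(|\xi|+|\xi|^{p-1}),\\
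W_F(\xi)\ge cV(\xi)-C,\qquad W_F(\xi)\ge c|\xi|^p-C|\xi|^2.
\end{gathered}
\end{equation}

\begin{lemma}[Persistence of stability]\label{lem:open}
If $(F_0,\nu_0)$ is strongly stable, there are $\eps_0,c_0>0$ such that
\begin{equation}\label{eq:open}
\int_\Pi W_F(\nabla w)\ge c_0\int_\Pi V(\nabla w)\qquad\text{for all }w\in{\rm Lip}_c(\R^d;\R^d)
\end{equation}
whenever $|F-F_0|\le2\eps_0$ and $|\nu_\Pi-\nu_0|\le\eps_0$. The same holds with $\R^d$ in place of $\Pi$.
\end{lemma}

\begin{proof}
For $F=F_0$ and $\nu_\Pi=\nu_0$, the term $DW(F_0):\nabla w$ integrates to zero. So \eqref{eq:open} follows from a convex combination of \eqref{eq:BM} and the last inequality in \eqref{eq:WF}. If $F\to F_0$ and $R\to{\rm Id}$ in $SO(d)$, then $|W_F(\xi R)-W_{F_0}(\xi)|\le o(1)V(\xi)$ uniformly in $\xi$. For $|\xi|\le1$ this follows from the continuity of $D^2W$, and for $|\xi|\ge1$ from the growth of $DW$. A rotation and a translation of the variables give the general case. For the last assertion, translate the support of $w$ into $\Pi$.
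\end{proof}

Until the end of Section \ref{sec:main} we fix a strongly stable pair $(F_0,\nu_0)$, and constants may depend on it. We decrease $c_0$ so that also $W_F\ge c_0V-C$. A pair $(F,\Pi)$ is \emph{allowed} in $B_1$ if $|F-F_0|\le2\eps_0$ and either $B_{3/4}\subset\Pi$ or $|\nu_\Pi-\nu_0|\le\eps_0$. Its \emph{traction} is
\[
\bm t=0\ \text{ if }B_{3/4}\subset\Pi,\qquad\bm t=DW(F)\nu_\Pi\ \text{ otherwise}.
\]
For other balls both notions are defined by rescaling.

\begin{lemma}[Caccioppoli inequality]\label{lem:Cacc}
Let $B_1$ be $\omega$-flat with respect to $\Pi$, with $\omega$ small, and let $(F,\Pi)$ be allowed. Then for every $b\in\R^d$,
\[
\int_{A\cap B_{1/4}}V(\nabla y-F)\le C\int_{A\cap B_{1/2}}V(y-Fz-b)\,{\rm d}z+C|\bm t|^2+C\omega^{1/4}.
\]
\end{lemma}

\begin{proof}
The main task is to transfer \eqref{eq:open} to the cracked set $A$. We show that every adapted $v$ vanishing outside $B_{1/2}$ satisfies
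\begin{equation}\label{eq:Gar}
I:=\int_AV(\nabla v)\le C\int_A\big(W(F+\nabla v)-W(F)\big)+C|\bm t|^2+C\omega^{1/4}.
\end{equation}

\step{1}{The linear term} Let $s=\omega^{1/2}$. Let $\tilde v\in SBV(\Pi_s;\R^d)$ be obtained from $\chi_Av$ by truncating each component at $\pm s^{-1/2}$. By Lemma \ref{lem:flat}(ii), $|D^j\tilde v|(\Pi_s)\le Cs^{1/2}$. We have $|\nabla\tilde v|\le\chi_A|\nabla v|$ on $\Pi_s$, and $\chi_{\Pi_s}\nabla\tilde v=\chi_A\nabla v$ a.e.\ outside
\[
N_0=\big((A\triangle\Pi_s)\cap B_1\big)\cup\big(A\cap\{|v|>s^{-1/2}\}\big).
\]
By Lemma \ref{lem:Sob}(i), $|N_0|\le Cs(1+I)$.

We have $(DW(F)-\bm t\otimes\nu_\Pi):D\tilde v(\Pi_s)=0$. Indeed, either this matrix annihilates $\nu_\Pi$, or $B_{3/4}\subset\Pi$ and $\tilde v$ has compact support in $\Pi_s$. Using the Cauchy--Schwarz inequality on $N_0$, we obtain
\begin{equation}\label{eq:lin}
\Big|\int_ADW(F):\nabla v\Big|\le C|\bm t|I^{1/2}+Cs^{1/2}(1+I).
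\end{equation}

\step{2}{The remainder} Let $m\in\mathbb N$. Since $\sum_{j\ge1}2^{j(p-1)}|\xi|\chi_{\{|\xi|>2^j\}}\le C|\xi|^p$, there is $M\in\{2,4,\dots,2^m\}$ with
\[
M^{p-1}\int_{\{|\nabla\tilde v|>M\}}|\nabla\tilde v|\le CI/m.
\]
If $B_{3/4}\subset\Pi$, extend $\tilde v$ by zero and put $O=\R^d$. Otherwise extend it by even reflection and put $O=\Pi_s$. Let $w$ be the Lipschitz truncation of the extension at level $M$, see \eqref{eq:Lip}. The set $N=N_0\cup\{w\ne\tilde v\}$ satisfies
\[
M^p|N|\le CI/m+C2^{mp}s^{1/2}(1+I).
\]
Outside $N$ we have $\chi_A\nabla v=\chi_O\nabla w$ a.e. On $N$ we use $W_F-c_0V\ge-C$ and $|\nabla w|\le CM$. By \eqref{eq:open},
\[
\int_A(W_F-c_0V)(\nabla v)\ge\int_O(W_F-c_0V)(\nabla w)-CM^p|N|\ge-CM^p|N|.
\]
We choose $m$ large and then $\omega$ small. Together with \eqref{eq:lin} and Young's inequality, this proves \eqref{eq:Gar}.

\step{3}{Conclusion} Let $u=y-Fz-b$, which belongs to $L^p(A\cap B_{1/2})$ by Lemma \ref{lem:Sob}. For $\frac14\le r<r'\le\frac12$ let $v=\varphi u$, where $\varphi$ is a cut-off function between $B_r$ and $B_{r'}$. By \eqref{eq:elmin},
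\[
\int_A\big(W(F+\nabla v)-W(F)\big)\le\int_A\big(W_F(\nabla v)+W_F(\nabla u-\nabla v)-W_F(\nabla u)\big).
\]
The last integrand vanishes outside $B_{r'}\setminus B_r$. So \eqref{eq:Gar} and \eqref{eq:WF} give
\[
\int_{A\cap B_r}V(\nabla u)\le C\int_{A\cap B_{r'}\setminus B_r}V(\nabla u)+\frac C{(r'-r)^p}\int_{A\cap B_{1/2}}V(u)+C|\bm t|^2+C\omega^{1/4}.
\]
We conclude by filling the hole and applying the iteration lemma \cite[Lemma 6.1]{Gi}.
\end{proof}

\subsection{Decay of the excess: Proof of Proposition \ref{prop:eps}}\label{sec:eps}

For an allowed pair $(F,\Pi)$ in $B_r(x)$, with traction $\bm t$, the \emph{elastic excess} is
\[
\Phi=r^{-d}\int_{A\cap B_r(x)}V(\nabla y-F)+|\bm t|^2.
\]

\begin{lemma}[Decay of the elastic excess]\label{lem:decay}
There is $C_*$ such that for every $\tau\in(0,\frac1{16})$ there are $\eps_\tau,C_\tau>0$ with the following property. Let $0\in A$, let $B_1$ be $\omega$-flat with respect to $\Pi$, and let $(F,\Pi)$ be allowed, with $|F-F_0|\le\eps_0$ and $\Phi+\omega\le\eps_\tau$. Then there is $F'$ with $|F'-F|\le C_*\Phi^{1/2}$ and
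\begin{equation}\label{eq:decay}
\tau^{-d}\int_{A\cap B_\tau}V(\nabla y-F')+\iota\,|DW(F')\nu_\Pi|^2\le C_*\tau^2\Phi+C_\tau\omega^{1/4},
\end{equation}
where $\iota=0$ if $B_\tau\subset\Pi$ and $\iota=1$ otherwise.
\end{lemma}

\begin{proof}
Suppose that the statement fails for some $\tau$ and for a constant $C_*$ to be fixed below. Let $(y_k,A_k,F_k,\Pi_k)$ be a counterexample for $\eps_\tau=1/k$ and $C_\tau=k$, and put $\lambda_k=\Phi_k^{1/2}\to0$. As the choice $F'=F_k$ fails, we have $0<k\omega_k^{1/4}\le\tau^{-d}\lambda_k^2$.

\step{1}{Compactness} Let $u_k=\lambda_k^{-1}\chi_{A_k}(y_k-F_kz-b_k)$, with $b_k$ given by Lemma \ref{lem:Sob}(ii). Then $\int_{B_1}|\nabla u_k|^2+\lambda_k^{p-2}|\nabla u_k|^p\le1$. On $B_{1/2}$, the sequence $u_k$ is bounded in $L^{2d'}$, and $\lambda_k^{1-2/p}u_k$ is bounded in $L^{pd'}$.

Along a subsequence, $F_k\to F$, $\bm t_k/\lambda_k\to\bm t$, and $\Pi_k\cap B_1\to\Pi\cap B_1$ for a half-space $\Pi$. By \eqref{eq:dens}, $0\in\overline\Pi$. By $GSBV$ compactness we may also assume that, on $B_{1/2}$,
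\[
u_k\to u\ \text{ in }L^2,\qquad\nabla u_k\rightharpoonup\nabla u\ \text{ in }L^2,\qquad\lambda_k^{1-2/p}u_k\to0\ \text{ in }L^p\text{ if }p>2.
\]
The limit vanishes outside $\Pi$. By Lemma \ref{lem:flat}(ii) it has no jump in $\Pi$, so $u\in W^{1,2}(\Pi\cap B_{1/2};\R^d)$, with norm at most $C$.

\step{2}{The linear problem} Let $\varphi\in C_c^\infty(B_{1/2};\R^d)$. By \eqref{eq:elmin}, $\int_{A_k}DW(\nabla y_k):\nabla\varphi=0$. Moreover,
\[
\int_{A_k}DW(F_k):\nabla\varphi=\int_{\partial\Pi_k}\bm t_k\cdot\varphi\,{\rm d}\HH+O(\omega_k),
\]
and $|DW(F_k+\xi)-DW(F_k)-D^2W(F_k)\xi|\le CV(\xi)$. We divide by $\lambda_k$ and pass to the limit. With $\mathbb C=D^2W(F)$ this gives
\[
\int_\Pi\mathbb C\nabla u:\nabla\varphi+\int_{\partial\Pi}\bm t\cdot\varphi\,{\rm d}\HH=0.
\]
By \eqref{eq:open}, $\int_\Pi\mathbb C\nabla\varphi:\nabla\varphi\ge2c_0\int_\Pi|\nabla\varphi|^2$ for all such $\varphi$, and $\mathbb C$ is uniformly Legendre--Hadamard elliptic. Difference quotients therefore bound all tangential derivatives of $\nabla u$, and the equation bounds the normal ones. So $\|u\|_{C^2(\overline\Pi\cap B_{1/4})}\le C$, with $C$ independent of $\tau$ and $\Pi$, and $(\mathbb C\nabla u)\nu_\Pi+\bm t=0$ on $\partial\Pi\cap B_{1/4}$.

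\step{3}{Conclusion} Put $F'_k=F_k+\lambda_k\nabla u(0)$. If $B_{3\tau}\not\subset\Pi_k$ along the subsequence, then $\partial\Pi$ meets $\overline B_{3\tau}$, and
\[
\lambda_k^{-1}|DW(F_k')\nu_{\Pi_k}|\to|\bm t+(\mathbb C\nabla u(0))\nu_\Pi|\le C\tau.
\]
Otherwise we pass to a subsequence with $B_{3\tau}\subset\Pi_k$, and no traction term occurs at the scales $\tau$ and $4\tau$. For large $k$, the pair $(F'_k,\Pi_k)$ is allowed in $B_{4\tau}$, and this ball is $(4\tau)^{-d}\omega_k$-flat. Lemma \ref{lem:Cacc} and Step 1 give
\begin{align*}
\limsup_{k\to\infty}\frac{\tau^{-d}}{\lambda_k^2}\int_{A_k\cap B_\tau}V(\nabla y_k-F'_k)&\le\frac C{\tau^{d+2}}\int_{\Pi\cap B_{2\tau}}|u-u(0)-\nabla u(0)z|^2+C\tau^2\\
&\le C\tau^2.
\end{align*}
If $C_*$ is large enough, $F'_k$ has the required properties for large $k$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:eps}]
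We use the deviation from minimality $\psi$ defined in Appendix \ref{sec:app}.

\step{1}{Decay of the surface excess} Let $B_\rho(x)$ be $\omega$-flat with $\omega$ small, and suppose that $\rho^{-d}\int_{A\cap B_\rho(x)}V(\nabla y-F)\le1$ for some $F$ with $|F-F_0|\le\eps_0$. Let $b$ be the constant given by Lemma \ref{lem:Sob}(ii) for $y$. Let $\varphi$ be a cut-off function supported in $B_{\rho/2}(x)$ and equal to $1$ near $\overline B_{\rho/4}(x)$.

For a set $D$ with $D\triangle A\Subset B_{\rho/4}(x)$, we use the competitor $(\chi_D(b+(1-\varphi)(y-b)),D)$. It has no collapsed voids in $B_{\rho/4}(x)$ and no new ones elsewhere. By Lemma \ref{lem:Sob}(ii), its elastic energy in $B_\rho(x)$ is at most $C\rho^d$. Optimizing over $D$ gives
\begin{equation}\label{eq:psi}
\psi(A,B_{\rho/4}(x))+2\,\HH(K\cap B_{\rho/4}(x))\le C\rho^d.
\end{equation}
Let $\tau<2^{-6}$. If $e(x,\rho,\nu)$ is small in terms of $\tau$, then \eqref{eq:psi} and \eqref{eq:Tam} provide a unit vector $\nu'$ with
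\begin{equation}\label{eq:edecay}
e(x,\tau\rho,\nu')\le C(d)\,\tau\,e(x,\rho,\nu)+C_\tau\rho.
\end{equation}

\step{2}{Iteration} Fix $\tau<2^{-6}$ such that $C(d)\tau\le\frac14$ in \eqref{eq:edecay} and $C_*\tau^2\le\frac14$. Let $x\in A\cap B_{r/2}(x_0)$, and put $\rho_k=\tau^kr/2$ and $a_k=2^{-k}\eps$. We construct half-spaces $\Pi_k$ with normals $\nu_k$, and matrices $F_k$ with $|F_k-F_0|\le\eps_0$, such that:
\begin{itemize}
\item[(a)] $e(x,\rho_k,\nu_k)\le C_1a_k$;
\item[(b)] $B_{\rho_k}(x)$ is $\omega_k$-flat with respect to $\Pi_k$, where $\omega_k=C_2a_k^{1/4}$;
\item[(c)] $(F_k,\Pi_k)$ is allowed in $B_{\rho_k}(x)$, with elastic excess $\Phi_k\le C_3a_k^{1/16}$.
\end{itemize}
The constants $C_1,C_2,C_3$ are chosen large in this order, and then $\eps$ is chosen small. For $k=0$ we use the given $F_0,\nu_0$, together with \eqref{eq:small} and Lemma \ref{lem:flat}(i).

Assume that the construction has been made up to $k$. Then \eqref{eq:edecay} gives $\nu_{k+1}$ and (a), because $\rho_k\le a_k$. Lemma \ref{lem:flat}(i) gives $\Pi_{k+1}$ and (b). Let $F_{k+1}$ be the matrix given by Lemma \ref{lem:decay}. Then $|F_{k+1}-F_0|\le C_*\sum_{j\le k}\Phi_j^{1/2}\le\eps_0$.

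Suppose that $B_{3\rho_{k+1}/4}(x)\not\subset\Pi_{k+1}$. By \eqref{eq:dens}, $\partial\Pi_{k+1}$ then meets this ball. By (b), the half-spaces $\Pi_k$ and $\Pi_{k+1}$ differ in $B_{\rho_{k+1}}(x)$ by a volume of at most $C\omega_k\rho_{k+1}^d$. Hence $\partial\Pi_k$ meets $B_{\rho_{k+1}}(x)$, and $|\nu_{k+1}-\nu_k|\le C\omega_k$. The same reasoning then applies at all earlier steps, so $|\nu_{k+1}-\nu_0|\le C\sum_j\omega_j\le\eps_0$. Moreover, $\iota=1$ in \eqref{eq:decay}, so this estimate controls the new traction up to an error $C\omega_k$.

If instead $B_{3\rho_{k+1}/4}(x)\subset\Pi_{k+1}$, the new traction is zero and there is no condition on $\nu_{k+1}$. In both cases $(F_{k+1},\Pi_{k+1})$ is allowed and $\Phi_{k+1}\le\frac12\Phi_k+C\omega_k^{1/4}$. This proves (c).

\step{3}{Conclusion} By Step 2 and the monotonicity of $\psi$ with respect to the ball, \eqref{eq:psi} holds for all $x\in A\cap B_{r/2}(x_0)$ and all $\rho\le r/2$. So $K$ has density zero at each of its points in $B_{r/2}(x_0)$, and hence $\HH(K\cap B_{r/2}(x_0))=0$. A ball that misses $A$ has $\psi=0$, and any other ball lies in a ball of twice the radius centered on $A$. Therefore $\psi(A,B_\rho)\le C\rho^d$ for all small balls $B_\rho\subset B_{r/2}(x_0)$.

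By Theorem \ref{thm:Tam}(ii), $A$ is the subgraph of a $C^{1,1/2}$ function near each point of $\partial^*A\cap B_{r/2}(x_0)$. There $y$ is a Sobolev function on the interior of $A$. Finally, (c), \eqref{eq:dens}, and Campanato's criterion show that $\nabla y$ is H\"older continuous on $A\cap B_{r/2}(x_0)$.
\end{proof}

\subsection{Blow-up at typical points: Proof of Proposition \ref{prop:balls}}\label{sec:blowup}

Let $x\in\partial^*A$ be typical, with trace $Y(x)$ and tangential gradient $L$. Choose coordinates with $\nu_A(x)=e_d$, and put $\Pi=\{z_d<0\}$ and $B^-=\Pi\cap B_{1/2}$. Let $\rho_k\to0$ realize the lower limit in $\Theta(x)$, and set
\[
A_k=(A-x)/\rho_k,\qquad y_k(z)=\chi_{A_k}(z)\,\frac{y(x+\rho_kz)-Y(x)}{\rho_k}.
\]
For these configurations $B_1$ is $\omega_k$-flat with respect to $\Pi$, where $\omega_k\to0$. The next lemma needs no stability assumption.

\begin{lemma}[Blow-up limits]\label{lem:blow}
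Along a subsequence, $y_k\to\chi_\Pi\hat y$ in $L^p(B_{1/2})$, where $\hat y\in W^{1,p}(B^-;\R^d)$ and $\int_{B^-}W(\nabla\hat y)\le\Theta(x)$. The trace of $\hat y$ on $\partial\Pi$ is $z\mapsto Lz$. Moreover, $\hat y$ minimizes $\int_{B^-}W(\nabla w)$ among all $w\in W^{1,p}(B^-;\R^d)$ that agree with $\hat y$ near $\partial B_{1/2}$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:Sob}(ii), Lemma \ref{lem:flat}(ii), and $GSBV$ compactness, there are $b_k$ such that a subsequence of $\chi_{A_k}(y_k-b_k)$ converges in $L^p(B_{1/2})$ to some $\chi_\Pi\hat y$ with $\hat y\in W^{1,p}(B^-;\R^d)$. The energy bound follows from lower semicontinuity.

Let $\zeta\in C^1_c(\R^d)$ and $\varphi\in C^1_c(B_{1/2})$. We apply the divergence theorem to $\varphi\,\zeta(y_k)e_d$ on $A_k$. The collapsed voids contribute $o(1)$, and the trace is approximately differentiable at $x$. Hence
\[
\int_{A_k}\big(\zeta(y_k)\,\partial_d\varphi+\varphi\,\nabla\zeta(y_k)\cdot\partial_dy_k\big)\to\int_{\partial\Pi}\varphi\,\zeta(Lz)\,{\rm d}\HH.
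\]
If $|b_k|\to\infty$ along a subsequence, the left-hand side would tend to zero for all $\zeta$ and $\varphi$, which is impossible. So we may take $b_k=0$. The left-hand side then converges to $\int_{\partial\Pi}\varphi\,\zeta(\hat y)\,{\rm d}\HH$. This identifies the trace.

Let $w\in W^{1,p}(B_{1/2};\R^d)$ agree with $\hat y$ on $B^-\setminus B_r$, where $r<\frac12$. Let $\mu$ be a weak$^*$ limit of $\chi_{A_k}(1+|\nabla y_k|^p+|\nabla w|^p)$. Increasing $r$, we may assume that $\mu(\partial B_r)=0$. We use \eqref{eq:elmin} with $v=\varphi(y_k-w)$, where $\varphi$ is a cut-off function between $B_r$ and $B_{r+h}$. Since $\chi_{A_k}(y_k-w)\to0$ in $L^p(B_{1/2}\setminus B_r)$, lower semicontinuity gives
\[
\int_{\Pi\cap B_r}W(\nabla\hat y)\le\int_{\Pi\cap B_r}W(\nabla w)+C\mu(\overline B_{r+h}\setminus B_r).
\]
Letting $h\to0$ proves minimality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:balls}]
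Now $L=F_0|_{\partial\Pi}$, and $(F_0,e_d)$ is strongly stable. We extend $\hat y$ by $F_0z$ to the upper half of $B_{1/2}$. By Lemma \ref{lem:blow} the extension belongs to $W^{1,p}$.

\step{1}{Opposite inner variations} Let $\varphi\in C_c^\infty(B_{1/2};[0,1])$ with $\varphi=1$ on $B_{1/4}$. For small $|s|$ put
\[
\Psi_s(z)=z+s\varphi(z)e_d,\qquad h_s=W\big(\nabla\hat y\,(\nabla\Psi_s)^{-1}\big)\det\nabla\Psi_s.
\]
For $s>0$ consider the layers $S_s^-=\{-s\varphi\le z_d<0\}$ and $S_s^+=\{0\le z_d<s\varphi\}$. Both have measure $s\int_{\partial\Pi}\varphi\,{\rm d}\HH+o(s)$. The maps $\hat y\circ\Psi_{\pm s}^{-1}$ are competitors for $\hat y$ on $B^-$. The first discards the layer $S_s^-$, and the second inserts the affine layer $S_s^+$. Adding the two inequalities and changing variables, we get
\[
\int_{S_s^-}h_s\le\int_{S_s^+}h_{-s}+\int_{B^-}(h_s+h_{-s}-2h_0).
\]
We have $|\partial_sh_s|\le C(1+|\nabla\hat y|^p)$. So the last integral is $o(s)$ by dominated convergence, and the right-hand side equals $W(F_0)|S_s^-|+o(s)$. By coercivity it follows first that
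\begin{equation}\label{eq:layer1}
\int_{S_s^-}(1+|\nabla\hat y|^p)=O(s).
\end{equation}
Hence $h_s$ may be replaced by $h_0$ on the left-hand side with an error $O(s^2)$, and
\begin{equation}\label{eq:layer2}
\int_{S_s^-}\big(W(\nabla\hat y)-W(F_0)\big)\le o(s).
\end{equation}

\step{2}{Use of stability} Let $u=\hat y-F_0z$. The restriction $w_s$ of $u\circ\Psi_s^{-1}$ to $\{z_d>0\}$ belongs to $W^{1,p}$ and vanishes outside $\Psi_s(S_s^-)$. By a change of variables, \eqref{eq:layer1}, and \eqref{eq:layer2},
\[
\int_{\{z_d>0\}}\big(W(F_0+\nabla w_s)-W(F_0)\big)=\int_{S_s^-}\big(W(\nabla\hat y)-W(F_0)\big)+O(s^2)\le o(s).
\]
The pair $(F_0,-e_d)$ is strongly stable, and \eqref{eq:open} extends to $w_s$ by density. We conclude that $\int_{S_s^-}V(\nabla u)=o(s)$.

The layer $S_s^-$ contains at least $cs^{1-d}$ disjoint half-balls $\Pi\cap B_s(z_0)$ with $z_0\in\partial\Pi\cap B_{1/8}$. Since $u=0$ on $\partial\Pi$, the Poincar\'e inequality shows that one of them satisfies
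\begin{equation}\label{eq:halfball}
s^{-d}\int_{\Pi\cap B_s(z_0)}V(u/s)=o(1)\qquad\text{as }s\to0.
\end{equation}

\step{3}{Return to $y$} We apply Lemma \ref{lem:Cacc} to $y_k$ in $B_s(z_0)$ with the pair $(F_0,\Pi)$, whose traction is zero. By \eqref{eq:halfball} and the convergence in Lemma \ref{lem:blow}, we can fix $s$ so small that
\[
\limsup_{k\to\infty}\,(s/4)^{-d}\int_{A_k\cap B_{s/4}(z_0)}V(\nabla y_k-F_0)\le\eps/2.
\]
Put $x_k=x+\rho_kz_0$ and $r_k=s\rho_k/4$. Since $e(x,\rho_k,\nu_0)\to0$, condition \eqref{eq:small} holds for large $k$. Finally $A_k\to\Pi$, so $\liminf_kP(A_k;B_{s/8}(z_0))\ge|B'_{s/8}|>0$.
\end{proof}

\section{Applications}\label{sec:appl}

We return to arbitrary $\delta>0$. Besides \eqref{eq:W}, we now make the usual single-well assumption of finite elasticity:
\begin{equation}\label{eq:well}
W=0\ \text{ on }SO(d),\qquad W(F)\ge c\dist^2(F,SO(d))\ \text{ for all }F\in\R^{d\times d}.
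\end{equation}

\begin{example}
The density
\[
W(F)=|F|^{2d}-2d^d\det F+d^d=\big(|F|^{2d}-d^d(\det F)^2\big)+d^d(\det F-1)^2
\]
is frame-indifferent, isotropic, and polyconvex, and it satisfies \eqref{eq:W} with $p=2d$. By the inequality of arithmetic and geometric means, the first term on the right is nonnegative, vanishes only if all singular values agree, and near $SO(d)$ controls their variance. This gives \eqref{eq:well}.
\end{example}

\subsection{Material voids in finite elasticity}

Neither of the next two theorems has a stability hypothesis.

\begin{theorem}[Regularity under a bound on the mean curvature]\label{thm:elastic}
Let $W$ satisfy \eqref{eq:W} and \eqref{eq:well}. There is $c_*=c_*(d,W)>0$ such that for every $\delta>0$ and every $(\Lambda,r_0)$-minimizer of $\EE_\delta$, $\HH$-almost every $x\in\Gamma$ with
\begin{equation}\label{eq:Hsmall}
\delta^2\big(\Lambda+|\bm H(x)|\big)\le c_*
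\end{equation}
is strongly stable and regular. If $2\delta^2\Lambda\le c_*$, this applies to
\begin{itemize}
\item[(i)] $\HH$-a.e.\ point of the collapsed voids $K$;
\item[(ii)] $\HH$-a.e.\ point of $\partial^*A$ that lies on the boundary of a ball of radius $2(d-1)\delta^2/c_*$ contained in the void.
\end{itemize}
\end{theorem}

By \eqref{eq:R2}, minimizers satisfy $\sigma(B_r(x))\le C(d)r^{d-1}$ in admissible balls, for every $\delta$. The convergences assumed below therefore always hold along a subsequence.

\begin{theorem}[Small-strain limit]\label{thm:limit}
Let $W$ satisfy \eqref{eq:W} and \eqref{eq:well}, let $\delta_k\to0$, and let $(y_k,A_k)$ be $(\Lambda,r_0)$-minimizers of $\EE_{\delta_k}$ with $A_k\to A$ in $L^1_{\rm loc}(\Omega)$. Suppose that the restrictions of $\HH$ to the regular and to the singular points of $(y_k,A_k)$ converge locally weakly$^*$ to $\mu_{\rm reg}$ and $\mu_{\rm sing}$. Then
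\[
\mu_{\rm reg}\ge\HH\llcorner\partial^*A\qquad\text{and}\qquad\mu_{\rm sing}(\partial^*A)=0.
\]
In particular, $\mu_{\rm sing}=0$ if the surface measures converge to $\HH\llcorner\partial^*A$.
\end{theorem}

The last result concerns the original variational problems. It does not require \eqref{eq:well}.

\begin{proposition}[Volume constraint and higher regularity]\label{prop:exact}
Let $\Omega$ be connected. Suppose that, with respect to compactly supported perturbations, $(y,A)$ minimizes either $\EE_\delta+\lambda|\Omega\setminus A|$ for some $\lambda\in\R$, or $\EE_\delta$ under the constraint of a fixed volume $|A|\in(0,|\Omega|)$. Then $(y,A)$ is a $(\Lambda,r_0)$-minimizer for some $\Lambda$ and $r_0$. Near every regular and strongly stable point of $\partial^*A$, both $\partial A$ and $y|_A$ are of class $C^\infty$, and for a constant $\lambda$,
\begin{equation}\label{eq:EL}
DW(\nabla y)\nu_A=0,\qquad\bm H+\delta^{-2}W(\nabla y)=\lambda\qquad\text{on }\partial A.
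\end{equation}
\end{proposition}

\subsection{Proofs of the applications}

\begin{proof}[Proof of Theorem \ref{thm:elastic}]
\step{1}{Stability near $SO(d)$} Let $R\in SO(d)$ and $\nu\in\mathbb S^{d-1}$, and let $w$ be Lipschitz with support in $B_{\rho/2}$. On the half-ball $B_\rho\cap\{z\cdot\nu<0\}$, the rigidity estimate \cite[Theorem 3.1]{FJM} gives $R'\in SO(d)$ with
\[
\int|R+\nabla w-R'|^2\le C\int\dist^2(R+\nabla w,SO(d))\le C\int W(R+\nabla w),
\]
where $C$ does not depend on $\rho$. As $\nabla w=0$ on more than half of the half-ball, the same bound holds for $\int|R-R'|^2$, and hence for $\int|\nabla w|^2$. So $(R,\nu)$ is strongly stable. By Lemma \ref{lem:open} and compactness, there is $\eps_1=\eps_1(d,W)>0$ such that $(F,\nu)$ is strongly stable whenever $\dist(F,SO(d))\le\eps_1$ and $DW(F)\nu=0$.

\step{2}{The strain at a typical point} By scaling and Proposition \ref{prop:split}, it suffices to consider $\delta=1$ and a typical $x\in\partial^*A$ that satisfies \eqref{eq:Theta} and \eqref{eq:Hsmall}. Let $\nu=\nu_A(x)$, and let $\hat y$ and $L$ be as in Lemma \ref{lem:blow}. Then $\int_{B^-}W(\nabla\hat y)\le Cc_*$. The rigidity estimate on $B^-$, the Poincar\'e inequality, and the trace theorem give $R\in SO(d)$ with $|L-R|_{\nu^\perp}|^2\le Cc_*$.

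Let $F$ minimize $W$ among the linear extensions of $L$. Then $DW(F)\nu=0$. Comparing with the extension that maps $\nu$ to $R\nu$, we get $W(F)\le Cc_*$ if $c_*\le1$. By \eqref{eq:well} and Step 1, $(F,\nu)$ is strongly stable if $c_*$ is small. Theorem \ref{thm:main}(ii) now gives the first assertion.

Assertion (i) follows from the bound $|\bm H|\le\Lambda$ on $K$. If a ball of radius $\rho$ in the void touches a density point of a good piece, then $\bm H\ge-(d-1)/\rho$ there. Together with $\bm H\le\Lambda$, this gives (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
Fix $x\in\partial^*A$ and $\theta\in(0,1)$. Lemma \ref{lem:ABP} is invariant under scaling, so it holds for every $\delta$. For small $r$, and then for large $k$, it applies to $A_k$ in $B_{2r}(x)$. On the resulting good pieces $|\bm H|\le C/r$, so \eqref{eq:Hsmall} holds for large $k$. By Theorem \ref{thm:elastic},
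\[
\mu_{\rm reg}(\overline B_r(x))\ge(1-\theta)|B'_r|.
\]
Differentiation of measures gives $\mu_{\rm reg}\ge\HH\llcorner\partial^*A$.

Take coordinates with $x=0$ and $\nu_A(x)=e_d$, and let $U=B'_r\times(-\theta r,\theta r)$. By \eqref{eq:dens}, for small $r$ and large $k$ the set $A_k$ does not meet the top of this cylinder. For all but countably many $r$ we can apply \eqref{eq:R2} to every $A_k$. For small $r$ this gives $\mu(U)\le(1+C\theta)|B'_r|$, where $\mu=\mu_{\rm reg}+\mu_{\rm sing}$. Since $\mu(B_r(z))\le Cr^{d-1}$ for all small balls, we can write $\mu\llcorner\partial^*A=f\,\HH\llcorner\partial^*A$. At a Lebesgue point $x$ of $f$ we obtain $f(x)\le1+C\theta$. Hence $f\le1$ a.e., and $\mu_{\rm sing}(\partial^*A)=0$. The last assertion follows because $\mu$ is bounded by the limit of the surface measures.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:exact}]
In the penalized case take $\Lambda=|\lambda|$. In the constrained case choose two smooth vector fields $X_1,X_2$ with disjoint compact supports in $\Omega$ and $\int_A\Div X_i=1$. Transporting $(y,A)$ by ${\rm id}+sX_i$ changes the volume by $s+o(s)$, and by \eqref{eq:W} it changes the energy by at most $C|s|$. A sufficiently small ball misses one of the two supports. So the volume of a competitor $(\tilde y,D)$ in this ball can be restored at a cost of at most $C|A\triangle D|$. This proves the first assertion.

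Near a regular point of $\partial^*A$, outer variations give $\Div DW(\nabla y)=0$ in the interior of $A$ and $DW(\nabla y)\nu_A=0$ on $\partial A$. The tensor $W(\nabla y)\,{\rm Id}-\nabla y^TDW(\nabla y)$ is continuous up to $\partial A$, and it is divergence free by inner variations supported in the interior. Its normal trace is $W(\nabla y)\nu_A$. General inner variations therefore give the second equation of \eqref{eq:EL} in the weak sense, with a Lagrange multiplier $\lambda$ in the constrained case.

If $\nabla y\in C^{k,\alpha}$, Schauder's estimates for the mean curvature equation give $\partial A\in C^{k+2,\alpha}$. At a strongly stable point, the corresponding matrix $F$ equals $\nabla y(x)$. Indeed, both are critical points of the convex function $b\mapsto W(F+b\otimes\nu)$, whose Hessian at $b=0$ is positive definite. By \eqref{eq:open}, the linearized traction problem is thus coercive near $x$, so it is elliptic and satisfies the complementing condition. The estimates of \cite{ADN}, applied to difference quotients, then give $y\in C^{k+2,\alpha}$. Induction on $k$ completes the proof.
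\end{proof}

\appendix

\section{Some auxiliary results}\label{sec:app}

\subsection{Generalized special functions of bounded variation}

We refer to \cite[Chapter 4]{AFP} and \cite[Section 2]{DFT}. The space $GSBV^p$ consists of the maps $u$ with components in $GSBV$, $\nabla u\in L^p$, and $\HH(J_u)<\infty$. It is a vector space and is closed under multiplication by characteristic functions of sets of finite perimeter. Its elements have finite one-sided traces $\HH$-a.e.\ on rectifiable sets.

For scalar $u$, the coarea formula reads
\[
\int_\R\HH\big(S\cap\partial^*\{u>t\}\setminus J_u\big)\,{\rm d}t=\int_S|\nabla u|\qquad\text{for Borel sets }S.
\]
Let $D$ be bounded, open, and convex, and let $b$ be a median of $u$ on $D$. By the $L^1$ Poincar\'e inequality, $|S|\le C\diam(D)P(S;D)$ whenever $S\subset D$ and $|S|\le|D|/2$. Choosing good levels in $(b,b+\ell)$ and $(b-\ell,b)$, we obtain for every $\ell>0$
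\begin{equation}\label{eq:P0}
|D\cap\{|u-b|>\ell\}|\le C(d)\diam(D)\Big(\frac1\ell\int_D|\nabla u|+\HH(J_u\cap D)\Big).
\end{equation}
For vector functions we apply this to each component.

We use Ambrosio's compactness and semicontinuity theorems in the following form, see \cite[Theorem 4.36]{AFP} and \cite[Theorem 2.8]{DFT}. Let $B$ be a ball, and suppose that $\|u_k\|_{L^1(B)}+\|\nabla u_k\|_{L^q(B)}+\HH(J_{u_k})$ is bounded, where $q>1$. Then a subsequence converges a.e.\ to some $u\in GSBV^q$, the gradients converge weakly in $L^q$, and $\HH(J_u\cap U)\le\liminf_k\HH(J_{u_k}\cap U)$ for every open $U\subset B$. If $q=p$ and $W$ satisfies \eqref{eq:W}, then also $\int_UW(\nabla u)\le\liminf_k\int_UW(\nabla u_k)$.

Finally, let $f\in SBV(\R^d;\R^d)$ have compact support, and let $M>0$. Extending $f$ from the set where the maximal function of $|Df|$ is at most $2M$, as in \cite[Section 5.3]{AFP}, gives $w\in{\rm Lip}_c(\R^d;\R^d)$ with
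\begin{equation}\label{eq:Lip}
|\nabla w|\le CM,\qquad|\{w\ne f\}|\le\frac CM\Big(\int_{\{|\nabla f|>M\}}|\nabla f|+|D^jf|(\R^d)\Big).
\end{equation}

\subsection{Almost minimal boundaries}

For a set $A$ of finite perimeter and a ball $B$ define
\begin{align*}
\psi(A,B)&=P(A;B)-\inf\{P(D;B)\colon D\triangle A\Subset B\},\\
{\rm Exc}(A,B)&=P(A;B)-|D\chi_A(B)|=\min_{|\nu|=1}\int_{\partial^*A\cap B}(1-\nu_A\cdot\nu)\,{\rm d}\HH.
\end{align*}
Part (i) below is the Main Lemma of \cite{Ta}. It requires no minimality of $A$. Part (ii) is a case of the regularity theorem of the same work.

\begin{theorem}[Tamanini]\label{thm:Tam}
{\rm (i)} For every $\beta\in(0,2^{-4})$ there are $\eta_\beta,C_\beta>0$, depending only on $d$ and $\beta$, such that ${\rm Exc}(A,B_r(x))\le\eta_\beta r^{d-1}$ implies
\begin{equation}\label{eq:Tam}
{\rm Exc}(A,B_{\beta r}(x))\le C(d)\,\beta^d\,{\rm Exc}(A,B_r(x))+C_\beta\,\psi(A,B_r(x)).
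\end{equation}

{\rm (ii)} Suppose that $\psi(A,B_\rho)\le C\rho^d$ for all sufficiently small balls $B_\rho$ in an open set $U$. Then near each point of $\partial^*A\cap U$, the set $A$ agrees up to a null set with the subgraph of a $C^{1,1/2}$ function in suitable coordinates.
\end{theorem}

\end{document}
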